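\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbf F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\bu}{\mathbf u}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\ext}{ext}

\begin{document}
\title[Polyanalytic sampling and interpolation in two variables]{Lattice sampling and interpolation in polyanalytic Bargmann--Fock spaces of two variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Abreu showed that density alone decides which lattices are sampling or interpolating for the polyanalytic Fock spaces of one variable. We characterize these lattices in two variables, for every order of polyanalyticity and with no assumption on the lattice. The Nyquist inequality belongs to a family of inequalities indexed by coherent sheaves on a complex torus, and the whole family is necessary and sufficient. For the spaces of total order $n$ we reduce it to arithmetic: at most $n+1$ explicit inequalities if the torus is not algebraic, and a recursion on the roots of an integral quadratic form if it is. The main tool is a finite rank theorem for solutions of a weighted $\db$-equation.
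\end{abstract}
\maketitle

\section{Introduction}

This paper determines all lattice sampling and interpolating sequences for the Bargmann--Fock spaces of polyanalytic functions on $\C^2$. Equivalently, it determines the lattices in $\mathbb R^4$ over which the associated vector of Hermite functions generates a Gabor superframe or a super Riesz sequence.

\subsection{Overview}
Let $\cA\subset\mathbb N_0^d$ be a set of $N\ge1$ multi-indices which contains, with each $\alpha$, every $\alpha'\le\alpha$. The space $\F^{\cA}(\C^d)$ consists of the functions
\[
F(z)=\sum_{\alpha\in\cA}\bar z^\alpha f_\alpha(z),\quad f_\alpha\text{ entire},\qquad \|F\|^2=\int|F|^2e^{-\pi|z|^2}<\infty .
\]
For $\cA=\{|\alpha|<n\}$ we write $\F^n(\C^d)$. Boxes $\cA$ give the spaces with multi-index order in \cite{Ab}. A lattice $\Gamma$ is \emph{sampling} if the map $F\mapsto(e^{-\pi|\gamma|^2/2}F(\gamma))\in\ell^2(\Gamma)$ is bounded below, and \emph{interpolating} if it is onto. Let $D$ be the density of $\Gamma$.

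For $d=1$, Abreu \cite[Theorems 4 and 6]{Ab} proved the \emph{Nyquist rule}: sampling is equivalent to $D>N$, and interpolation to $D<N$. His duality principles hold for every $d$, but the rule is false for $d=2$.

From now on $d=2$. Let $\Lambda=\{\lambda:\operatorname{Im}(\lambda\cdot\bar\gamma)\in\Z\text{ for all }\gamma\in\Gamma\}$ be the adjoint lattice. The torus $X=\C^2/\Lambda$ has volume $D$. Its N\'eron--Severi group $\NS$ consists of the \emph{Riemann forms}, the Hermitian $2\times2$ matrices $H$ with $\operatorname{Im}H(\Lambda,\Lambda)\subset\Z$. The torus is algebraic exactly when one of them is positive definite \cite{BL}. For a coherent sheaf, or a complex, with Chern character $(r,H,e)$ put
\[
\chi_t=e+tD\tr H+rDt^2,\qquad \deg_t=\tfrac12\tr H+rt,\qquad \mu=\frac{\tr H}{2r}.
\]
Let $\cJ\subset\cO_X$ be the ideal of germs with $\partial^\alpha f(0)=0$ for all $\alpha\in\cA$. Then $\chi_t(\cJ)=Dt^2-N$.

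A \emph{test map} is a morphism $\phi:S\to\cJ$ from a torsion-free coherent sheaf. We attach to it the numbers
\[
a=-\mu_{\min}(S),\qquad b=-\mu_{\max}(\ker\phi),
\]
where $\mu_{\min},\mu_{\max}$ are the extreme Harder--Narasimhan (HN) slopes. We set $a=-\infty$ if $S=0$, and $b=\infty$ if $\phi$ is injective.

\medskip\noindent\textbf{Theorem 2.} \emph{Let $\cA$ and $\Gamma$ be arbitrary.}
\begin{enumerate}
\item[(a)] \emph{$\Gamma$ is sampling for $\F^{\cA}(\C^2)$ if and only if $\chi_1(S)<D-N$ for every test map with $a<1\le b$ that is not an isomorphism.}
\item[(b)] \emph{$\Gamma$ is interpolating for $\F^{\cA}(\C^2)$ if and only if $\chi_1(S)<0$ for every test map with $a\le1<b$ and $S\ne0$.}
\end{enumerate}
\emph{If $X$ is not algebraic, injective test maps suffice.}

\medskip
The choices $S=0$ in (a) and $S=\cJ$ in (b) give the Nyquist inequalities. For $\F^n(\C^2)$, where $N=\binom{n+1}2$, the sheaves can be eliminated.

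\medskip\noindent\textbf{Theorem 3.} \emph{Suppose that $X$ is not algebraic. Let $\delta$ be the area of its unique elliptic curve through $0$, or $\infty$ if there is none. Then $\Gamma$ is sampling for $\F^n(\C^2)$ if and only if $D>\binom{n+1}2$ and $\delta>n$. It is interpolating if and only if $D<\binom{n+1}2$ and}
\[
D<k\delta+\binom{n-k+1}2,\qquad 1\le k\le n .
\]

For algebraic $X$ and $t>0$, $t\neq1$, Section 5 constructs a finite list $\Delta_t$ of roots of an integral quadratic form built from $\NS$. The construction takes finitely many steps and uses only $n$, $t$, $\NS$ and the symplectic form on $\Lambda$. Each root has a Chern character. Put $\theta_t=\chi_t-rD(t-1)^2$.

\medskip\noindent\textbf{Theorem 4.} \emph{Suppose that $X$ is algebraic. Then $\Gamma$ is sampling for $\F^n(\C^2)$ if and only if $\theta_t>0$ on $\Delta_t$ for some $0<t<1$. It is interpolating if and only if $\theta_t<0$ on $\Delta_t$ for some $t>1$.}

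\subsection{The results of Gr\"ochenig--Lyubarskii, Luef--Testorf--Wang and Lahoz--Rojas}
The sampling half of Abreu's theorem is equivalent to the superframe theorem of Gr\"ochenig and Lyubarskii \cite{GL1}. In \cite{GL2} the same authors found lattices in $\C^2$ that violate the Nyquist rule for $N=1$, among them the complexified hexagonal lattice. Luef and Wang \cite{LW} connected the problem with Seshadri constants of tori. With Testorf \cite{LTW}, they obtained sufficient density conditions for Hermite superframes and multiwindow frames, under a transcendence assumption on the lattice.

The closest precedent for Theorem 2 is algebraic. Jiang and Pareschi \cite{JP} attach cohomological rank functions to sheaves twisted by rational multiples of a polarization. On abelian surfaces, Lahoz and Rojas \cite{LR} express these functions through Bridgeland stability, and Rojas \cite{Ro} computes them for the ideal of one point in Picard rank one. Our use of stability follows \cite{LR}. The Fock weight, however, is in general a transcendental class on a torus that need not be algebraic. The isogenies and Fourier--Mukai transforms of those papers are then unavailable.

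\subsection{Technical summary of proofs}
We compare two Gaussian weights, with parameters $s<t$. A function that vanishes on $\Lambda$ at level $s$, multiplied by an obstruction to interpolation at level $t$, is a $\db$-closed form at the negative level $s-t$. It therefore has a unique primitive. Large determinants of these primitives are entire functions with Gaussian decay, so they vanish. Hence the primitives generate a periodic sheaf of \emph{finite} rank. Repeating the construction yields a test map.

The extension sheaves in this argument are those of Serre's construction, as used by Reider \cite{Re}. The finite rank property is the new point.

For $\F^n$ we then observe that $\cJ$ comes from a line bundle on the Kummer surface of $X$. Such an object is rigid, and its HN factors can be followed numerically across walls. The idea of doing this for spherical objects on K3 surfaces is taken from Liu \cite{Liu}, building on \cite{BM}.

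\subsection{Organization of the paper}
Section 2 collects the standard tools, and Section 3 constructs the test maps. Theorem 2 is proved in Section 4, and Theorems 3 and 4 in Section 5. Section 6 describes what remains open.

\section{Background}

\subsection{Duality}
For $t\in\mathbb R$ and $\lambda\in\Lambda$ let
\[
\beta^t_\lambda f(z)=e^{\pi t(z\cdot\bar\lambda-|\lambda|^2/2)}f(z-\lambda).
\]
This is a projective representation of $\Lambda$, unitary for the weight $e^{-\pi t|z|^2}$. It commutes with $\db$, and $\beta^{s+t}_\lambda(fg)=\beta^s_\lambda f\cdot\beta^t_\lambda g$. We call $t$ the \emph{level} and omit it when it is clear. For $t>0$ let $\mathcal F_t$ be the Fock space of entire functions with this weight, and define
\[
R_t:\mathcal F_t\to\ell^2(\Lambda\times\cA),\qquad R_tF=\big(\partial^\alpha(\beta_\lambda F)(0)\big)_{\lambda,\alpha}.
\]

\noindent\textbf{Theorem A} \cite[Theorems 3 and 5]{Ab}. \emph{$\Gamma$ is sampling for $\F^{\cA}$ if and only if $R_1$ is onto. It is interpolating if and only if $R_1$ is bounded below.}

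\medskip
The proofs in \cite{Ab} need only that $\F^\cA$ is the orthogonal sum of the true polyanalytic spaces $\mathcal F^\alpha$, $\alpha\in\cA$. This passes from boxes to every $\cA$. Indeed, $\F^\cA$ is defined by $\db^\gamma F=0$ for $\gamma\notin\cA$, and $\db^\gamma$ injects $\mathcal F^\alpha$ into $\mathcal F^{\alpha-\gamma}$ if $\gamma\le\alpha$ and annihilates it otherwise.

\begin{lemma}\label{open}
If $R_1$ is bounded below, so is $R_t$ for $t$ near $1$. Otherwise $\ker R_t\neq0$ for all $t>1$. If $R_1$ is onto, so is $R_t$ for $t$ near $1$. Otherwise $\ker R_t^*\ne0$ for all $0<t<1$.
\end{lemma}

\begin{proof}
Absorb the weight into the functions, and let $T_t$ be $R_t$ or $R_t^*$. We first recall Sj\"ostrand's argument \cite{Sj}. The kernels of $T_t$ and of the Fock projection have Gaussian decay off the diagonal. So both operators commute with $w_y=e^{-\epsilon|\cdot-y|}$ up to a relative error $O(\epsilon)$. A lower bound for $T_t$ in $L^2$ or in $L^\infty$ therefore implies the same bound with the weight $w_y$, uniformly in $y$. The mean value inequality then gives $|f(y)|\le C\|w_yT_tf\|_1$, which implies both lower bounds.

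Suppose that $T_{t_j}$ is not bounded below for a sequence $t_j\to1$, possibly constant. Choose $f_j$ with $\|f_j\|_\infty=1$ and $\|T_{t_j}f_j\|_\infty\to0$. After shifts by $\Lambda$, we have $|f_j|\ge1/2$ somewhere in a fixed compact set. A subsequence then converges locally to a bounded $f\ne0$ with $T_1f=0$. Thus $T_1$ is not bounded below, which proves both openness claims.

If $T=R$, this $f$ lies in $\ker R_t$ for all $t>1$. If $T=R^*$, it is a relation $\sum c_{\lambda\alpha}\partial^\alpha(\beta^1_\lambda F)(0)=0$ with bounded coefficients, valid on $\mathcal F_t$ for $t<1$. Write $\beta^1_\lambda F=\beta^{1-t}_\lambda1\cdot\beta^t_\lambda F$. Leibniz's rule turns the relation into a nonzero element of $\ker R_t^*$.
\end{proof}

\subsection{Sheaves on the torus}
Real $(1,1)$-classes on $X$ are Hermitian matrices, with $H\cdot H=2D\det H$. We write $t$ for $tI$, and inequalities between classes are matrix inequalities. We have $\chi_t=\int_X\ch\cdot e^{tI}$ and
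\begin{equation}\label{taylor}
\chi_t=\chi_s+2D(t-s)\deg_s+rD(t-s)^2 .
\end{equation}
Slope-semistable torsion-free sheaves satisfy Bogomolov's inequality $H\cdot H\ge2re$. It gives
\begin{equation}\label{bog}
r\chi_t\le D\det(H+rt)\le D\deg_t^2 .
\end{equation}

\subsection{Weighted sections}
Let $p:\C^2\to X$ be the projection and $E$ a Hermitian holomorphic vector bundle on $X$. The operators $\beta_\lambda^t$ act on currents with values in $p^*E$. Let $U$ be a ball containing a closed fundamental domain, and $\|\cdot\|_{\ell,U}$ the Sobolev norm of order $\ell\in\Z$ on $U$. The space $W^\ell_t$ is defined by the norm
\[
\|f\|^2=\sum_\lambda\|\beta^t_\lambda f\|^2_{\ell,U}.
\]
Another ball gives an equivalent norm, and $W^0_t$ is the weighted $L^2$ space. A section is \emph{$t$-bounded} if its shifts $\beta^t_\lambda f$ are uniformly bounded on $U$. We use three standard facts.

\smallskip
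(F1) Any family of global sections of a coherent sheaf generates a coherent subsheaf. An injective morphism of coherent sheaves is a topological embedding on their Fr\'echet spaces of sections \cite{GR}. Thus a section is estimated on a compact set by its image on a larger one.

(F2) If $t<0$, each closed scalar $(0,1)$-current $f\in W^\ell_t$ equals $\db g$ for a unique $g\in W^\ell_t$, and $\|g\|\le C\|f\|$. Indeed, by Bochner--Kodaira the Laplacian $\Box$ has a positive lower bound in degrees $(0,0)$ and $(0,1)$. By ellipticity it is an isomorphism $W^{\ell+2}_t\to W^\ell_t$ there, and $g=\db^*\Box^{-1}f$.

(F3) A closed invariant subspace of $W^0_t$ has a von Neumann dimension $\dim$, with the usual rank--nullity formula for bounded equivariant maps. If its reproducing kernel is smooth, $\dim$ is the integral over $X$ of the weighted trace of that kernel. Spectral subspaces of $\Box$ over bounded intervals have finite $\dim$. The spaces $\cH^q_t(E)$ of $L^2$ harmonic $(0,q)$-forms satisfy
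\[
\sum_q(-1)^q\dim\cH^q_t(E)=\chi_t(E).
\]
This is Atiyah's index theorem in its projective form \cite{At}, \cite[\S2.3]{Gr}. The Hodge star identifies $\cH^q_t(E)$ antilinearly with $\cH^{2-q}_{-t}(E^\vee)$.

\smallskip
If $S$ is torsion-free, then $E=S^{\vee\vee}$ is a vector bundle and $E/S$ has finite length. Let $K_t(S)\subset\cH^0_t(E)$ consist of the sections lying in $p^*S$, and put $h_t(S)=\dim K_t(S)$. For $S_0\subset S$, (F1) shows that $K_t(S_0)$ consists of the elements of $K_t(S)$ lying in $p^*S_0$.

Choose one lift of each point in the support of $E/S$, and let $Q_0$ be the sum of the stalks of $p^*(E/S)$ at these lifts. The map
\[
\cH_t^0(E)\to\ell^2(\Lambda,Q_0),\qquad f\mapsto([\beta_\lambda f])_\lambda,
\]
has kernel $K_t(S)$. Let $C_t(S)\subset\ell^2(\Lambda,Q_0^*)$ be the annihilator of its range. By (F3),
\begin{equation}\label{index}
h_t(S)=\chi_t(S)+\dim C_t(S)+\dim\cH^1_t(E)-\dim\cH^2_t(E).
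\end{equation}
In particular, for $t>0$ we have $h_t(\cJ)=\dim\ker R_t=\chi_t(\cJ)+\dim\ker R_t^*$.

\begin{lemma}\label{pos}
Let $S$ be torsion-free of rank $r\ge1$, and $E=S^{\vee\vee}$.
\begin{enumerate}
\item[(i)] If $t$-bounded holomorphic sections span $p^*S$ generically, then $c_1(S)+rt\ge0$. If $K_t(S)$ does, then $c_1(S)+rt>0$ and $\mu_{\min}(S)>-t$.
\item[(ii)] If $\mu_{\max}(S)\le-t$, then $K_t(S)=0$. If $\mu_{\min}(S)\ge-t$, then $\cH^2_t(E)=0$.
\item[(iii)] $h_t(S)$ is nondecreasing in $t$.
\item[(iv)] A test map with $a\le t\le b$ satisfies $\chi_t(S)\le h_t(\cJ)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a nonzero wedge product of $r$ sections. By the Appell--Humbert theorem it is an entire function $f$ with $|f|^2e^{-\pi(c_1(S)+rt)(z,z)}$ bounded, respectively integrable. If the form had a negative, respectively nonpositive, direction, then $f$ would vanish on almost all lines in that direction. For the claim on $\mu_{\min}$, apply this to the torsion-free quotients of $S$.

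(ii) The subsheaf generated by $K_t(S)$ is periodic, so it descends to $X$. If it is nonzero, its slope exceeds $-t$ by (i). The second claim is the first one for $E^\vee$ at level $-t$.

(iii) Let $s<t$ and $y\in\C^2$. Multiplication by $e^{\pi(t-s)(z\cdot\bar y-|y|^2/2)}$ is a contraction $K_s(S)\to K_t(S)$ which preserves the weighted value at $y$. So the weighted reproducing kernel at $y$ increases with the level.

(iv) By (ii), $K_t(S)\to K_t(\cJ)$ is injective and $\cH^2_t(E)=0$. Now use \eqref{index}.
\end{proof}

\section{From weighted sections to coherent sheaves}

\subsection{Definitions}
Fix $s<t$ and a torsion-free sheaf $S$ of rank $r\geq1$ such that $K=K_s(S)$ generates $p^*S$. Let $E=S^{\vee\vee}$, and let $\Sigma\subset\C^2$ be the discrete set where $p^*S\ne p^*E$. We choose $U$ with $\partial U\cap\Sigma=\emptyset$, and fix an integer $\ell$, large in terms of the length of $E/S$.

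Let $\cU$ be the space of $p^*E^\vee$-valued $(0,1)$-currents $u\in W^{-\ell}_{-t}$ such that $u(f)$ is $\db$-closed for every local section $f$ of $p^*S$. For $f\in K$ and $u\in\cU$, Cauchy's estimates give
\[
\sum_\lambda\|u(\beta_\lambda f)\|^2\le C\sum_{\lambda,\lambda'}\|\beta_{\lambda'} u\|^2_{-\ell,U}\|\beta_{\lambda+\lambda'}f\|^2_{C^\ell(U)}\le C\|u\|^2\|f\|^2,
\]
with the norm of $W^{-\ell}_{s-t}$ on the left. By (F2) there is a unique $g(f,u)\in W^{-\ell}_{s-t}$ with $\db g(f,u)=u(f)$. Uniqueness shows that $g$ is bilinear and that $g(\beta_\lambda f,\beta_\lambda u)=\beta_\lambda g(f,u)$. Hence
\begin{equation}\label{bessel}
\sum_\lambda\|g(\beta_\lambda f,u)\|^2=\sum_\lambda\|g(f,\beta_\lambda u)\|^2\le C\|f\|^2\|u\|^2 .
\end{equation}

For $\bu=(u_1,\dots,u_m)\in\cU^m$ let $\mathcal E_\bu$ be the sheaf on $\C^2$ of tuples $(f,g_1,\dots,g_m)$, where $f$ is a local section of $p^*S$ and the $g_j$ are distributions with $\db g_j=u_j(f)$. Dolbeault's lemma gives an exact sequence
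\[
0\to\cO^m\to\mathcal E_\bu\to p^*S\to0,
\]
so $\mathcal E_\bu$ is coherent and torsion-free. Each $f\in K$ has the lift $\hat f=(f,g(f,u_1),\dots,g(f,u_m))$. Let $G_\bu\subset\mathcal E_\bu$ be the subsheaf generated by these lifts.

On a small ball $V$ away from $\Sigma$ we can solve $\db w_j=u_j$ with $\|w_j\|_{-\ell,V}\le C\|u_j\|$. The holomorphic coordinates $(f,g_j-w_j(f))$ identify $\mathcal E_\bu$ with $p^*E\oplus\cO^m$ over $V$. On a smaller ball,
\begin{equation}\label{local}
|g(f,u_j)-w_j(f)|\le C\big(\|g(f,u_j)\|+\|u_j\|\,\|f\|_{0,V}\big).
\end{equation}

\subsection{The finite rank property}

\begin{lemma}\label{rank}
The rank of $G_\bu$ is at most $r+\deg_s(S)/(t-s)$, for all $m$ and $\bu$.
\end{lemma}

\begin{proof}
We may discard some of the $u_j$, without changing the rank, until the rank equals $r+m$. Choose $f_1,\dots,f_{r+m}\in K$ with
\[
\Phi=\hat f_1\wedge\dots\wedge\hat f_{r+m}\ne0 .
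\]
This is a holomorphic section of $\det\mathcal E_\bu=p^*\det E$. Cover $\partial U$ by balls as above. Then \eqref{bessel}, \eqref{local} and the maximum principle give $\sup_U|\Phi|\le C\prod\|f_i\|\prod\|u_j\|$.

In the local coordinates, $\Phi$ is a determinant with $r$ rows of level $s$ and $m$ rows of level $s-t$. Shifting all $f_i$ and $u_j$ by $\lambda$ preserves their norms and replaces $\Phi$ by $\beta_\lambda^\tau\Phi$, where $\tau=rs-m(t-s)$. Thus $\Phi$ is $\tau$-bounded. Lemma \ref{pos}(i) gives $c_1(S)+\tau\ge0$, and we take the trace.
\end{proof}

Fix $\bu$ such that $G=G_\bu$ has maximal rank. For every $u\in\cU$, the projection $G_{(\bu,u)}\to G$ is a surjection between torsion-free sheaves of equal rank, hence an isomorphism. So there is an $\cO$-linear map $\pi_u$ from $G$ to the sheaf of distributions with $\pi_u(\hat f)=g(f,u)$. It satisfies $\db\pi_u(\sigma)=u(\sigma')$, where $\sigma'$ is the image of $\sigma$ in $p^*S$.

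A section $\sigma$ of $G$ near a closed ball $\overline{U'}$ is a finite holomorphic combination of lifts. By \eqref{bessel},
\begin{equation}\label{pi}
\sum_\lambda\|\pi_{\beta_\lambda u}(\sigma)\|^2_{-\ell,U'}\le C_\sigma\|u\|^2 .
\end{equation}

\begin{lemma}\label{descent}
The map $G\to p^*S$ is the pullback of a surjection $S'\to S$ of torsion-free sheaves on $X$. The space $K_s(S')$ generates $p^*S'$ and maps onto $K_s(S)$. If $B=\ker(S'\to S)$ has rank $m\geq1$, then $c_1(B)+mt<0$ and $\mu_{\max}(B)<-t$.
\end{lemma}

\begin{proof}
By maximality, $G$ is the quotient of $\cO\otimes_\C K$ by the germs $\sum c_i\otimes f_i$ such that
\[
\sum c_if_i=0\quad\text{and}\quad\sum c_i\,g(f_i,u)=0\text{ for all }u\in\cU .
\]
The operators $\beta^{-s}_\lambda\otimes\beta^s_\lambda$ define an ordinary action of $\Lambda$ on $\cO\otimes K$, since the two cocycles cancel. This action covers the translations, preserves the relations above, and is compatible with the map to $p^*S$. So $G$ descends to a sheaf $S'$. By construction,
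\[
\beta^s_\lambda\hat f=\widehat{\beta^s_\lambda f},\qquad \beta^{-t}_\lambda\pi_u=\pi_{\beta_\lambda u}.
\]

Near $\partial U$ we have $G^{\vee\vee}\subset\mathcal E_\bu$. By (F1), \eqref{local} and the maximum principle, the norm in $p^*S'^{\vee\vee}$ satisfies
\[
\|\hat f\|_{0,U}\le C\Big(\|f\|_{0,U'}+\sum_j\|g(f,u_j)\|\Big)
\]
for a larger ball $U'$. Apply this to all $\beta_\lambda f$ and use \eqref{bessel}. It follows that $\hat f\in K_s(S')$.

On $p^*B$ each $\pi_u$ takes holomorphic values, so it is a holomorphic section of $p^*B^\vee$. Evaluation on finitely many generators of $p^*B$ over $U'$ is injective on $p^*B^\vee$. Hence (F1) and \eqref{pi} give $\pi_u\in K_{-t}(B^\vee)$. The $\pi_{u_j}$ are the coordinates on $p^*B$, so they span $p^*B^\vee$ generically. Lemma \ref{pos}(i) completes the proof.
\end{proof}

\subsection{Vanishing}

\begin{lemma}\label{vanish}
If $B=0$, then $h_t(S)=\chi_t(S)$.
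\end{lemma}

\begin{proof}
Now each $\pi_u$ is defined on $p^*S$, and $\db\pi_u(f)=u(f)$. By Lemma \ref{pos}, $\cH^2_t(E)=0$. We show that the other two correction terms in \eqref{index} vanish.

Let $u\in\cH^1_{-t}(E^\vee)\subset\cU$. Take balls $U\Subset U'\Subset U''$, and solve $\db w=u$ on $U'$ with $\|w\|_{0,U'}\le C\|u\|_{0,U''}$. Then $\pi_u-w$ is a morphism $p^*S\to\cO$, that is, a holomorphic section of $p^*E^\vee$. So $\pi_u$ is a smooth section of $p^*E^\vee$ with $\db\pi_u=u$. If $\sigma_1,\dots,\sigma_k$ generate $p^*S$ near $\overline{U'}$, then (F1) gives
\[
\|\pi_u\|_{0,U}\le C\Big(\|u\|_{0,U''}+\sum_i\|\pi_u(\sigma_i)\|_{-\ell,U'}\Big).
\]
Applying this to all $\beta_\lambda u$ and using \eqref{pi}, we get $\pi_u\in W^0_{-t}$. On a complete manifold, an $L^2$ harmonic form with an $L^2$ primitive is zero. Thus $\cH^1_t(E)=0$.

Next, write each $c\in Q_0^*$ as $f\mapsto\int T_c(f)\wedge dz_1\wedge dz_2$. Here $T_c$ is a $p^*E^\vee$-valued $(0,2)$-current made of holomorphic derivatives of Dirac masses in a holomorphic frame. Since $p^*S$ is an $\cO$-module, the current $T_c(f)$ vanishes for its sections $f$. Cutting off derivatives of the Bochner--Martinelli kernel, we get
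\begin{equation}\label{param}
T_c=\db v_c+\gamma_c ,
\end{equation}
where $v_c$ and $\gamma_c$ have compact support and are linear in $c$, and $\gamma_c$ is smooth. As $\ell$ is large, $v_c\in W^{-\ell}_{-t}$.

For $c=(c_\lambda)\in\ell^2(\Lambda,Q_0^*)$ put $T_c=\sum\beta^{-t}_{-\lambda}T_{c_\lambda}$, and define $v_c\in W^{-\ell}_{-t}$ and $\gamma_c\in W^0_{-t}$ in the same way. Then \eqref{param} still holds. If $c\in C_t(S)$, then $\gamma_c$ annihilates $\cH^0_t(E)$, so it is orthogonal to $\cH^2_{-t}(E^\vee)$.

Suppose $C_t(S)\ne0$. The dimension of the spectral subspace of $\Box$ over $(0,\epsilon)$ tends to $0$ with $\epsilon$. So for small $\epsilon$ there is $0\ne c\in C_t(S)$ with $\gamma_c$ orthogonal to that subspace too. Then $u=v_c+\db^*\Box^{-1}\gamma_c$ satisfies $\db u=T_c$, so $u\in\cU$. Consequently $u=\db\pi_u$ outside $\Sigma$.

Let $f$ be a holomorphic section of $p^*E$ near $x\in\Sigma$, and let $\psi$ be a cutoff with small support, equal to $1$ near $x$. Since $\db\psi$ is supported outside $\Sigma$,
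\[
\int\psi\,T_c(f)\wedge dz_1\wedge dz_2=-\int\db\psi\wedge\db\pi_u(f)\wedge dz_1\wedge dz_2=0 .
\]
Hence $c=0$, a contradiction.
\end{proof}

\subsection{Main result}

\begin{theorem}\label{lift}
Let $0<s<t$ and $K_s(\cJ)\ne0$. There is a test map $S\to\cJ$ with $a<s$, $t<b$ and
\[
h_s(\cJ)\le h_t(S)=\chi_t(S).
\]
If $S$ has rank $m+1$, then $mt\le-c_1(S)<(m+1)s$. In particular, the map is injective if $X$ is not algebraic.
\end{theorem}

\begin{proof}
The space $K_s(\cJ)$ generates the pullback of an ideal $S_0\subset\cJ$, and $K_s(S_0)=K_s(\cJ)$. Effective divisors on a torus are semipositive, so $c_1(S_0)\le0$. Lemma \ref{descent} produces surjections $\cdots\to S_2\to S_1\to S_0$. All the numbers $\deg_s(S_i)$ are positive by Lemma \ref{pos}(i), and each nonzero kernel lowers $\deg_s$ by at least $t-s$. So we reach a sheaf $S=S_i$ for which the next kernel is zero. By Lemmas \ref{pos}(iii) and \ref{vanish},
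\[
h_s(\cJ)\le h_s(S)\le h_t(S)=\chi_t(S).
\]
Lemma \ref{pos}(i) gives $a<s$ and the upper bound for $-c_1(S)$. The kernel of $S\to\cJ$ is an iterated extension of the kernels in Lemma \ref{descent}, which gives $t<b$ and the lower bound. If $m\ge1$, then $-c_1(S)$ is a positive definite Riemann form.
\end{proof}

\section{Sampling and interpolation in $\F^\cA(\C^2)$}

Theorem \ref{lift} provides test maps at levels near $1$. To reach level $1$ itself we must bound their ranks.

\subsection{Definitions}
Let $\cB_t$ be the abelian category of two-term complexes, in the derived category of $X$, whose kernel is torsion-free with $\mu_{\max}\le-t$ and whose cokernel has $\mu_{\min}>-t$. The cokernel sits in degree $0$, and torsion sheaves have slope $+\infty$. For $t>0$, the subobjects of $\cJ$ in $\cB_t$ are exactly the test maps with $a<t\le b$. For $\epsilon>0$ put
\[
Z_{t,\epsilon}=-(\chi_t-\epsilon r)+i\deg_t,\qquad \nu=\frac{\chi_t-\epsilon r}{\deg_t}.
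\]

\noindent\textbf{Theorem B} \cite{Br}, \cite[Theorems 6.10 and 6.13]{MS}. \emph{If $X$ is algebraic, then $(\cB_t,Z_{t,\epsilon})$ is a Bridgeland stability condition, continuous in $\epsilon$. In particular, HN filtrations for $\nu$ exist. Semistable objects satisfy $H\cdot H\ge2re$.}

\medskip
To match the notation of \cite{MS}, let $\omega$ be the orthogonal projection of $I$ to $\NS\otimes\mathbb R$ for the intersection form. By the Hodge index theorem, $\omega$ is ample and $t'=2Dt/\omega^2\le t$. Take the $B$-field $-t'\omega$ and the ample class $\kappa\omega$ with $\kappa^2\omega^2/2=\epsilon+Dt(t-t')$. The heart is then $\cB_t$, and the slope is $(\nu-2D(t-t'))/(2D\kappa)$.

Mukai's lemma \cite[Lemma 2.7]{HMS} says that the HN factors $G_i$ of $\cJ$ satisfy
\[
\sum_i\ext^1(G_i,G_i)\le\ext^1(\cJ,\cJ)=2N+2 .
\]
By Riemann--Roch and Serre duality, a semistable $G\ne0$ has $\ext^1(G,G)=H\cdot H-2re+2\hom(G,G)\ge2$. So \emph{there are at most $N+1$ factors}. The first is a torsion-free sheaf of positive degree, so all have finite slope and $0<\deg_t(G_i)\le t$. By \eqref{bog},
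\begin{equation}\label{rnu}
r(G_i)\,\nu(G_i)\le Dt .
\end{equation}

\subsection{Boundedness}

\begin{lemma}\label{bounded}
Fix $M>0$. Consider the test maps of rank at most $M$ which satisfy $a<t\le b$ and $\chi_t(S)\ge-M$ for some $t\in[\frac12,2]$. They give only finitely many triples $(\ch S,a,b)$.
\end{lemma}

\begin{proof}
We may assume $S\ne0$. The image of $\phi$ has $0<\deg_t\le t$. The slope HN factors of $S$ have $\deg_t>0$, and those of $\ker\phi$ have $\deg_t\le0$. Hence all these degrees lie in $[-t,t]$. By \eqref{bog}, $\chi_t$ is bounded above on all the factors and on the image.

The number of factors is bounded and $\chi_t(S)\ge-M$, so $\chi_t$ is also bounded below on each factor. By \eqref{bog}, its matrix $H+rt$ has bounded trace and determinant bounded below, so it is bounded. Thus the Chern characters of the factors lie in a bounded part of a discrete group.
\end{proof}

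\subsection{Main result}

\begin{theorem}\label{main}
\emph{(a)} $\Gamma$ is sampling for $\F^\cA(\C^2)$ if and only if $\chi_1(S)<D-N$ for every test map with $a<1\le b$ that is not an isomorphism.

\emph{(b)} $\Gamma$ is interpolating if and only if $\chi_1(S)<0$ for every test map with $a\le1<b$ and $S\ne0$.

If $X$ is not algebraic, injective test maps suffice.
\end{theorem}

\begin{proof}
We use Theorem A and Lemma \ref{open} throughout.

\emph{Necessity.} Suppose that $\phi$ violates (b). Then $\deg_1(S)\ge0$, and \eqref{taylor} gives $\chi_t(S)>0$ for $t>1$. By Lemma \ref{pos}(iv), $\ker R_t\ne0$ for $1<t<b$. So $\Gamma$ is not interpolating.

Suppose that $\phi$ violates (a). The class $Q=[\cJ]-[S]=[\operatorname{coker}\phi]-[\ker\phi]$ has $\chi_1(Q)\le0$ and $\deg_1(Q)\ge0$. If $\deg_1(Q)=0$, the cokernel has finite length. In that case $\ker\phi\ne0$, since otherwise $\chi_1(Q)$ would be this length, which would be positive. So either $\deg_1(Q)>0$ or $r(Q)<0$. By \eqref{taylor}, $\chi_t(Q)<0$ for $t<1$ near $1$. Then $h_t(\cJ)\ge\chi_t(S)>\chi_t(\cJ)$, so $\Gamma$ is not sampling.

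\emph{Sufficiency.} If $\Gamma$ is not interpolating, then $h_s(\cJ)>0$ for all $s>1$. Theorem \ref{lift} gives $t_j\downarrow1$ and subobjects $S_j\subset\cJ$ in $\cB_{t_j}$ with
\begin{equation}\label{vb}
\chi_{t_j}(S_j)>0 .
\end{equation}
If $\Gamma$ is not sampling, then $h_s(\cJ)>\chi_s(\cJ)$ for all $0<s<1$. Choose $t\in(s,1)$ with $h_s(\cJ)>\chi_t(\cJ)$. Apply Theorem \ref{lift}, or take $S=0$ if $h_s(\cJ)=0$. We get $t_j\uparrow1$ and subobjects with
\begin{equation}\label{va}
\chi_{t_j}(S_j)>\chi_{t_j}(\cJ).
\end{equation}

We claim that the $S_j$ can be replaced by subobjects of bounded rank satisfying \eqref{vb}, respectively \eqref{va}, up to $o(1)$. They are to be nonzero in the first case and proper in the second. If $X$ is not algebraic, the $S_j$ are ideals and no change is needed.

If $X$ is algebraic, choose $\epsilon_j\downarrow0$ so that the inequality remains true for $\chi_{t_j}-\epsilon_jr$. Take the HN filtration of $\cJ$ for $Z_{t_j,\epsilon_j}$. Along a subsequence, the number of factors is constant and each slope has a limit in $[-\infty,\infty]$.

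In case \eqref{vb} the first slope is positive. Let the new $S_j$ be the step formed by the factors with limit slope $\ge0$. It is nonzero, and $\chi_{t_j}(S_j)\ge-o(1)$. The other factors have slopes below a negative constant, so their ranks are bounded below by \eqref{rnu}. All the ranks add up to $1$, so $r(S_j)$ is bounded.

In case \eqref{va} the last slope is negative. Let the new $S_j$ be the step formed by the factors with limit slope $>0$. It is proper, and its rank is bounded by \eqref{rnu}. The other factors have slopes at most $o(1)$, so $\chi_{t_j}(\cJ/S_j)\le o(1)$. This proves the claim.

By Lemma \ref{bounded} we may assume that $(\ch S_j,a,b)$ is constant. Let $j\to\infty$ in $a<t_j\le b$. In the first case we get $a\le1<b$ and $\chi_1(S_j)\ge0$. In the second we get $a<1\le b$ and $\chi_1(S_j)\ge D-N$.
\end{proof}

Away from the critical density there is also a finite test for the Nyquist rule.

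\begin{corollary}
Let $D\ne N$, and let $\tau_-<\tau_+$ be the numbers $1$ and $\sqrt{N/D}$ in increasing order. The Nyquist rule holds for $\Gamma$ and $\F^\cA(\C^2)$ unless there are an integer $m\ge0$ and a Riemann form $H\ne0$ with
\[
m\tau_+\le H\le(m+1)\tau_- .
\]
\end{corollary}

\begin{proof}
Suppose that the rule fails, and let $\tau_-<s<t<\tau_+$. Then $h_s(\cJ)>0$ and $h_t(\cJ)>\chi_t(\cJ)$: one inequality comes from Lemma \ref{open}, the other from the sign of $\chi(\cJ)$. Take $S$ from Theorem \ref{lift} and put $H=-c_1(S)$. If $H=0$, then $m=0$ and $S$ has finite colength $q$ in $\cJ$. This would give $h_t(\cJ)\le h_t(S)+q=\chi_t(\cJ)$, so $H\ne0$. As $s\downarrow\tau_-$ and $t\uparrow\tau_+$, only finitely many pairs $(m,H)$ occur, and we pass to the limit.
\end{proof}

\section{Sampling and interpolation in $\F^n(\C^2)$}

Here $\cJ=\mathfrak m^n$, where $\mathfrak m$ is the ideal of $0\in X$.

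\subsection{Tori that are not algebraic}
On such a torus the class of a curve is a degenerate semipositive form. Two such forms with different kernels would have a definite sum. So either $X$ has no curves, and we put $\delta=\infty$, or every curve is a sum of translates of one elliptic curve $C\ni0$, of area $\delta=D\tr[C]$. Let $N_k=\binom{n-k+1}2$ for $k<n$, and $N_k=0$ for $k\ge n$.

\begin{theorem}
If $X$ is not algebraic, then $\Gamma$ is sampling for $\F^n(\C^2)$ if and only if $D>N$ and $\delta>n$. It is interpolating if and only if $D<N$ and $D<k\delta+N_k$ for $1\le k\le n$.
\end{theorem}

\begin{proof}
Subsheaves of finite colength in $\cJ$, together with $S=0$, give exactly the Nyquist inequalities. Any other $S\subset\cJ$ has $S^{\vee\vee}=\cO(-C')$, where $C'$ is a sum of $k\ge1$ translates of $C$. Its colength in $S^{\vee\vee}$ is at least $N_k$. Hence
\[
a=\frac{k\delta}{2D},\qquad \chi_1(S)\le D-k\delta-N_k ,
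\]
with equality for $S=\cJ\cap\cO(-kC)$. If $\chi_1(S)\ge0$, then $a<1$ automatically. So Theorem \ref{main}(b) gives the stated conditions. When $D>N$, part (a) becomes $k\delta>N-N_k$ for all $k\ge1$. Finally, $N-N_k\le kn$, with equality for $k=1$.
\end{proof}

\subsection{Definitions for algebraic tori}
Let $\mathbb M$ be the group of tuples $x=(r,H,k,j)$, where $r,j\in\Z$, $H\in\NS$, and $k:\Lambda/2\Lambda\to\Z$ satisfies
\begin{equation}\label{parity}
k(\lambda+\lambda')+k(\lambda)+k(\lambda')+k(0)\equiv\operatorname{Im}H(\lambda,\lambda')\pmod2 .
\end{equation}
With sums over the sixteen cosets, put
\[
(x,x)=2r(r+j)-D\det H+\tfrac12\sum k^2,\qquad \ch x=\Big(r,\ H,\ 2j+\tfrac12\sum k\Big).
\]
A \emph{root} is an $x$ with $(x,x)=2$. Let $v_n$ be the root with $r=1$, $H=0$, $k(0)=-n$, all other values of $k$ equal to $n\bmod2$, and $j=-\frac14\sum k^2$. Then $\ch v_n=\ch\cJ$.

\smallskip
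\emph{Flips.} Let $\xi,\eta$ be independent roots with $m=-(\xi,\eta)\ge0$. A nilpotent module over the preprojective algebra $\Pi_m$ is a pair of finite-dimensional spaces with maps $x_i:V_1\to V_2$ and $y_i:V_2\to V_1$, $1\le i\le m$. We require that $\sum x_iy_i=0$, that $\sum y_ix_i=0$, and that all long products vanish. Its class is $(\dim V_1)\xi+(\dim V_2)\eta$.

Each of the two slopes $\pm\dim V_1/\dim(V_1\oplus V_2)$ assigns to a module the list, with multiplicities, of the classes of its stable factors. If the module is \emph{rigid}, that is, has no self-extensions, we call each list the \emph{flip} of the other.

This is well defined. By Mukai's lemma, the stable factors and the HN quotients of a rigid module are rigid, and a rigid stable module is determined by its class. At most one extension of two given modules is rigid, since a rigid isomorphism class is open in the space of extensions. So either list determines the module. Duality of vector spaces exchanges the two slopes.

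The flip depends only on $m$ and the multiplicities. For $m=0$ it is the identity. For $m=1$, if $\xi$ and $\eta$ occur $q$ and $q'$ times, the new list has the same sum and contains $\xi+\eta$ exactly $\min(q,q')$ times. In general it exchanges the two Lusztig data of an element of a rank two crystal $B(\infty)$; see \cite{BKT}.

\smallskip
\emph{The list $\Delta_t$.} Fix $t>0$, $t\ne1$. Let $\epsilon$ decrease from a sufficiently large value to $D(t-1)^2$. Replace the path $Z_{t,\epsilon}$ in $\operatorname{Hom}(\mathbb M,\C)$ by a sufficiently small generic perturbation $Z$, and start with the list $\{v_n\}$.

Suppose that at some point $Z$ maps a primitive rank two subgroup $P\subset\mathbb M$, containing a member of the list, into a real line. We show below that the roots in $P$ with $\operatorname{Im}Z>0$, if there are several, are nonnegative integer combinations of two of them, $\xi$ and $\eta$, with $(\xi,\eta)\le0$. Replace the part of the list lying in $P$ by its flip. The list at the end of the path is $\Delta_t$.

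\subsection{The Kummer surface}
Let $\rho:\tilde X\to X$ be the blow-up of the sixteen points $\lambda/2$, with exceptional curves $E_\lambda$. Let $q:\tilde X\to Y=\tilde X/\pm1$ be the quotient map, so that $Y$ is a K3 surface. We use the following results.

\medskip\noindent\textbf{Theorem C.}
\begin{enumerate}
\item \cite{BKR} \emph{$\Psi=R\rho_*q^*$ is an equivalence from $D^b(Y)$ to the $\pm1$-equivariant derived category of $X$.}
\item \cite{MMS} \emph{The stability conditions of Theorem B induce, continuously, stability conditions in Bridgeland's component $\operatorname{Stab}^\dagger(Y)$. An object $F$ is semistable exactly when the object underlying $\Psi F$ is.}
\item \cite{Br}, \cite[Theorem 2.15]{BM} \emph{The central charge is a local coordinate on $\operatorname{Stab}^\dagger(Y)$. Every class $x$ with $\chi(x,x)=2$ is the class of a stable object for each generic stability condition in it.}
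\item \cite[Lemma 2.7, Proposition 2.9]{HMS} \emph{The HN factors of a rigid object are rigid, and its stable factors are spherical.}
\item \cite{Da} \emph{The derived endomorphism algebra of a sum of distinct stable objects of one phase is formal. So the extension closure of two spherical ones with $\ext^1=m$ between them is the category of nilpotent $\Pi_m$-modules.}
\end{enumerate}

\begin{lemma}\label{list}
The construction of $\Delta_t$ is well defined and changes the list finitely many times. The slopes $\theta_t/\deg_t$ of the members of $\Delta_t$ are exactly the HN slopes of $\cJ$ for $Z_{t,\epsilon}$ with $\epsilon=D(t-1)^2$. All members have $\deg_t>0$.
\end{lemma}

\begin{proof}
Line bundles on $Y$ correspond to equivariant line bundles $\rho^*L\otimes\cO(\sum k(\lambda)E_\lambda)$ on which $-1$ acts trivially over every $E_\lambda$. Up to a common sign, it acts there by $(-1)^{k(\lambda)}$ times the value at $\lambda$ of the semicharacter of the symmetric bundle $L$. Hence $\NS(Y)$ is the group of pairs $(H,k)$ satisfying \eqref{parity}, with square $D\det H-\frac12\sum k^2$.

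Taking $j=\ch_2$ on $Y$, we identify $\mathbb M$ with the numerical Grothendieck group of $Y$. By Riemann--Roch, $(\cdot,\cdot)$ is the Euler form and $\ch x$ is the Chern character of $\Psi x$. The root $v_n$ is the class of a line bundle $L_n$. Since $R\rho_*\cO(-nE_0)=\mathfrak m^n$ and $R\rho_*\cO(E_\lambda)=\cO$, the object underlying $\Psi L_n$ is $\cJ$. Line bundles on a K3 surface are rigid.

For large $\epsilon$ the object $\cJ$ is stable. Indeed, every subobject has $\chi_t\le Dt^2$ by Lemma \ref{pos}(iv), and $\deg_t\le t$. A proper nonzero subobject either has finite colength, or rank at least $2$, or degree at most $t-c$, where $c>0$ is the least degree of a curve. In each case its slope is below $(Dt^2-N-\epsilon)/t$ once $\epsilon$ is large, uniformly in the subobject.

Lift the perturbed path to $\operatorname{Stab}^\dagger(Y)$. As the perturbation is small, the phases of the factors of $L_n$ stay in $(0,1)$. We claim that the list consists of the classes of the stable factors of $L_n$. This holds at the start.

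By genericity, at any point $\sigma$ of the path at most one subgroup $P$ is mapped into a line, and the order of phases in $P$ is reversed there. Let $x\in P$ be a root with $\operatorname{Im}Z(x)>0$. By (3), applied near $\sigma$, it is the class of a $\sigma$-semistable spherical object. By (4), it is a sum of classes of $\sigma$-stable spherical objects, all in $P$. Distinct stable objects of one phase have nonpositive Euler pairing. There cannot be three of them in $P$: one class would be a nonnegative combination of the other two, and would have nonpositive square. This gives $\xi$ and $\eta$.

The $\sigma$-stable factors of $L_n$ with classes outside $P$ remain its stable factors near $\sigma$. The HN factor with class in $P$ is a rigid nilpotent $\Pi_m$-module, by (4) and (5). Its stable factors just before and just after $\sigma$ are those for the two slopes in the definition of the flip. So the list of stable factors is constant on a small interval on each side of $\sigma$, and changes by the flip at $\sigma$. Compactness of the path gives the claim and the finiteness.

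At the end of the path, the filtration for a small perturbation refines the HN filtration for $Z_{t,\epsilon}$, with the same unperturbed slopes. By (2), $\Psi$ maps the latter to the HN filtration of $\cJ$.
\end{proof}

\subsection{Main result}

\begin{theorem}
If $X$ is algebraic, then $\Gamma$ is sampling for $\F^n(\C^2)$ if and only if $\theta_t>0$ on $\Delta_t$ for some $0<t<1$. It is interpolating if and only if $\theta_t<0$ on $\Delta_t$ for some $t>1$.
\end{theorem}

\begin{proof}
By Lemma \ref{list}, the first condition says that $\theta_t>0$ on all nonzero quotients of $\cJ$ in $\cB_t$. The second says that $\theta_t<0$ on all nonzero subobjects. By \eqref{taylor},
\[
\theta_t=\chi_1+2D(t-1)\deg_1 .
\]
By \eqref{bog}, $\theta_t(G)\le0$ for a torsion-free sheaf $G$ whose HN slopes $\mu$ lie between $-1$ and $-t$.

If $\Gamma$ is interpolating, then $h_t(\cJ)=0$ for some $t>1$. Every nonzero subobject then has $\theta_t<\chi_t\le0$.

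If $\Gamma$ is not interpolating, take $\phi$ violating Theorem \ref{main}(b), and any $t>1$. Then $\theta_t(S)\ge0$. Let $G\subset\ker\phi$ be the HN step with slopes above $-t$. Its slopes are below $-1$. So $S/G$ is a nonzero subobject of $\cJ$ in $\cB_t$ with $\theta_t\ge0$.

If $\Gamma$ is sampling, then $D>N$ and $R_t$ is onto for all $t$ near $1$. The necessity argument in Theorem \ref{main}, run at such a level $t<1$, gives $\chi_t(Q)>0$ for each nonzero quotient $Q$. If $Q\ne\cJ$, then $r(Q)\le0$ and so $\theta_t(Q)>0$. Also $\theta_t(\cJ)>0$ for $t$ near $1$.

If $\Gamma$ is not sampling, take $\phi$ violating Theorem \ref{main}(a), and any $0<t<1$. Then $\theta_t([\cJ]-[S])\le0$. Let $S'\subset S$ be the HN step with slopes above $-t$. The slopes of $S/S'$ lie in $(-1,-t]$. So $S'$ is a subobject of $\cJ$ in $\cB_t$ with $\theta_t(\cJ/S')\le0$. It is proper. Otherwise $S=\cJ\oplus\ker\phi$, and $a<b$ would force $\phi$ to be an isomorphism.
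\end{proof}

\begin{corollary}\label{inv}
Suppose that $g\in\operatorname{Sp}(4,\mathbb R)$ carries the imaginary parts of the Riemann forms of $\Lambda$ onto those of $g\Lambda$. Then, for every $n$, the lattice $g\Gamma$ is sampling (interpolating) for $\F^n(\C^2)$ if and only if $\Gamma$ is.
\end{corollary}

\begin{proof}
The number $D\det(H+t)$ is the Pfaffian of $\operatorname{Im}(H+t)$ on $\Lambda$, so $g$ preserves $D$, $\tr H$ and $\det H$. It therefore preserves algebraicity, $\mathbb M$, $v_n$ and $Z_{t,\epsilon}$. It also preserves $\delta$, the least positive value of $D\tr H$ on Riemann forms with $\det H=0$.
\end{proof}

\section{Applications and open problems}

\subsection{Applications}
Through the polyanalytic Bargmann transform \cite{Ab}, Theorems 2--4 describe the lattices over which the vector of Hermite functions $(h_\alpha)_{\alpha\in\cA}$ generates a superframe, or a super Riesz sequence, in $L^2(\mathbb R^2,\C^N)$. By Theorem A they also describe multiple interpolation and multiple sampling on every lattice in the analytic Fock space of $\C^2$.

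\subsection{Further questions}
For algebraic tori our criterion is a recursion, and we have not found a closed formula valid for all $n$. Each $\Delta_t$ is obtained in finitely many steps, but we give no bound on how close to $1$ the level $t$ must be taken. For general $\cA$ the ideal $\cJ$ need not be equivariantly rigid, so the reduction to arithmetic does not apply.

We prove nothing for $d\ge3$. There the obstructions to interpolation are $(0,d-1)$-currents, so the primitives $g(f,u)$ are no longer functions and Lemma \ref{rank} would need a replacement.

\end{document}
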